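\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{corollary}{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\slk}{\mathrm{sl}}
\newcommand{\val}{\mathrm{val}}

\title{A Better-than-$2$ Approximation for Weighted\\ $k$-Edge-Connected Spanning Subgraph,\\ with $k$ Part of the Input}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent In the weighted \emph{$k$-Edge-Connected Spanning Subgraph} problem ($k$-ECSS) the input is a graph with nonnegative edge costs and an integer $k$. The task is to find a cheapest $k$-edge-connected spanning subgraph. Equivalently, one has to raise the edge connectivity of an existing network by an arbitrary amount. A $2$-approximation has been known for over thirty years [Khuller and Vishkin'94]. Starting with [Byrka, Grandoni and Jabal Ameli'20], better factors were obtained when the connectivity has to grow by one.

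We give a randomized polynomial-time $(2-\eps^*)$-approximation for the general problem, where $\eps^*>0$ is an absolute constant. The costs are arbitrary and $k$ is part of the input.

For bounded $k$, we modify the directed relaxation locally so that many edges are used in both directions, with a saving that does not depend on $k$. For large $k$ we prove a dichotomy. Either the instance reduces, at small cost, to an instance with bounded $k$, or buying an independent sample of suitable edges already beats the factor $2$.
\end{abstract}

\section{Introduction}

A network that must survive any $k-1$ edge failures has to be $k$-edge-connected. In weighted $k$-ECSS we are given an integer $k$, a $k$-edge-connected multigraph $G=(V,E)$ and costs $c\in\mathbb{Q}_{\ge0}^E$. We look for a cheapest $F\subseteq E$ such that $(V,F)$ is $k$-edge-connected, and denote its cost by $OPT$. For $k=1$ this is the minimum spanning tree problem. For $k\ge2$ it is hard to approximate within some constant that does not depend on $k$ \cite{P10}. Khuller and Vishkin \cite{KV94} gave a $2$-approximation, and Jain \cite{J01} achieved the same factor for non-uniform requirements.

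If the edges of cost zero already form a $(k-1)$-edge-connected graph, one obtains the \emph{Connectivity Augmentation} problem. Byrka, Grandoni and Jabal Ameli \cite{BGJ20} were the first to beat the factor $2$ for it, with a $1.91$-approximation for unit costs. The factor was later lowered to $1.393$ \cite{CTZ21}, and Traub and Zenklusen \cite{TZ23} obtained $1.5+\eps$ for arbitrary costs. These algorithms rely on the cactus representation of minimum cuts, which no longer describes the problem when the connectivity has to grow by two or more.

For that case much less is known. For $k=2$, factors below $2$ hold for unit-cost Forest Augmentation \cite{GJT22}, and for positive costs of bounded aspect ratio by recent work of Hommelsheim and Kollenberg \cite{HK26}. For arbitrary costs, Fu, Klein and Koh \cite{FKK26} list beating $2$ as a major open problem for every $k\ge2$.

\subsection{Our Results and Techniques}

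We beat the factor $2$ for all $k$ at once, with one constant and one polynomial running time.

\begin{theorem}\label{thm:main}
There are an absolute constant $\eps^*>0$ and a randomized polynomial-time algorithm that, given $(G,c,k)$, returns a $k$-edge-connected spanning subgraph of expected cost at most $(2-\eps^*)OPT$.
\end{theorem}

\begin{corollary}
Given any graph, any set of weighted links and any target $k$, a cheapest set of links that makes the graph $k$-edge-connected can be approximated within $2-\eps^*$ in expectation.
\end{corollary}
\begin{proof}
Give cost $0$ to the existing edges and apply Theorem~\ref{thm:main}.
\end{proof}

The constant $\eps^*$ is extremely small and the degree of the polynomial is extremely large. The guarantee is relative to $OPT$, not to the cut LP.

The algorithm of \cite{KV94} replaces every edge by two opposite arcs and solves a directed problem exactly. It loses a factor $2$ because it pays for the two arcs separately. To save something, we need a near-optimal directed solution that uses many edges in both directions. We build one in three steps.
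\begin{enumerate}
\item \emph{Bounded $k$} (Section~\ref{sec:bounded}). We blend a fractional solution with local solutions. The weight of a local solution falls from $5/9$ to $0$ slowly enough that the slack of each cut absorbs the change. An edge used in both directions at weight $5/9$ is charged $10/9$ times its cost, so buying it is a gain. The local solutions come from a dynamic program or from a submodularity argument. The running time grows quickly with $k$, but the saving is independent of $k$.
\item \emph{Large $k$, bounded deficiency} (Section~\ref{sec:ring}). If every cut lacks only a bounded number of edges, then after a small payment the deficient cuts are intervals of a cyclic order. Such an instance is equivalent to one with bounded $k$.
\item \emph{Large deficiency} (Section~\ref{sec:far}). We define \emph{far} edges, which suffice to bring every deficiency down to a constant. If they are cheap, we are in the previous case. Otherwise we sample them independently. The sample nearly covers the cuts of large deficiency. On the other cuts it saves $2(1-1/e)>1$ times what it costs, up to small errors.
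\end{enumerate}

\subsection{Related Work}

For unit costs, $k$-ECSS has a $(1+2/k)$-approximation \cite{GGTW09}. For arbitrary costs one can find a $(k-O(1))$-edge-connected subgraph at the cost of the cut LP \cite{HKZ24,KS25}. Weighted Tree Augmentation admits the factors $1.5+\eps$ \cite{TZ25} and $1.49$ \cite{CDKS26}.

Several of our tools have earlier sources. Decomposing along a fractional solution and solving the pieces exactly goes back to Adjiashvili \cite{A17}, and was combined with round-or-cut in \cite{CTZ21}. Dynamic programming over thin parts of an optimum is central to \cite{TZ23,TZ25}. Our light children are analogous to the uncorrelated children of \cite{CDKS26}. We also use the shifting technique \cite{B94}, a weighted form of unbreakable decompositions \cite{CLPPS14}, the discrete convexity of arborescence packings \cite{T18} and the correlation gap \cite{CCPV07}. The proof of Lemma~\ref{lem:sample} follows the idea of quasi-uniform sampling \cite{V10}.

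\section{Arborescences and $k$-ECSS}\label{sec:tools}

Section~\ref{sec:directed} collects facts on the directed relaxation, and Section~\ref{sec:tree} gives a decomposition of weighted graphs. Omitted proofs are in Appendix~\ref{app:tools}.

Assume $k\ge2$. Replace each vertex of degree $d$ by a path on $d$ vertices in which consecutive vertices are joined by $k$ parallel edges of cost $0$. Attach each original edge to its own vertex of the path. This preserves $OPT$, and all degrees become at most $2k+1$.

Fix a root $r$. A \emph{cut} is a nonempty set $X\subseteq V\setminus\{r\}$, and its \emph{sides} are $X$ and $V\setminus X$. We write $\delta(X)$ for the edges with exactly one end in $X$, and $d_w(X)=w(\delta(X))$. A set $X$ \emph{splits} $S$ if both $S\cap X$ and $S\setminus X$ are nonempty. Two cuts \emph{cross} if they intersect and neither contains the other. A \emph{chain} is a sequence of sets in which consecutive sets intersect. We identify sets with their incidence vectors.

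\subsection{The Directed Relaxation}\label{sec:directed}

Let $A$ contain both orientations of every edge, each with the cost of the edge. For $x\in\mathbb{R}^E$, let $\vec x\in\mathbb{R}^A$ give both arcs the value of their edge. Let $\rho_z(X)$ be the total $z$-value of the arcs entering $X$, and
\[
P=\{z\in[0,1]^A:\ \rho_z(X)\ge k\text{ for every cut }X\}.
\]
For every rooted digraph, the polytope defined in this way is integral and one can optimize over it in polynomial time. Each of its integral points contains $k$ arc-disjoint spanning arborescences. These are theorems of Edmonds; see \cite[Ch.~53]{S03}.

For $F\subseteq E$, let $c_F$ be the arc costs with the arcs of $F$ set to $0$. To \emph{complete} $F$ is to add to it the edges underlying a $c_F$-optimal vertex of $P$. The result is always feasible.

\begin{lemma}\label{lem:round}
Let $z\in[0,1]^A$ satisfy $\rho_z(X)\ge k-\tau$ for all cuts, where $0\le\tau<1$. Then $\min\{1,z/(1-\tau)\}\in P$. Hence the completion of $F$ costs at most $c(F)+c_F(z)/(1-\tau)$.
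\end{lemma}
\begin{proof}
Suppose that $j<k$ arcs entering $X$ get the value $1$. The other arcs entering $X$ have $z$-value at least $k-j-\tau\ge(1-\tau)(k-j)$.
\end{proof}

\begin{lemma}\label{lem:dual}
Let $f=\min_{z\in P}c(z)$. One can compute numbers $u_X\ge0$, polynomially many of them nonzero, such that $\sum_Xu_X\le f$ and $c(z)\ge f+\sum_Xu_X(\rho_z(X)-k)$ for all $z\in[0,1]^A$.
\end{lemma}
\begin{proof}
Minimize $c(z)+f\tau$ subject to $\rho_z(X)+\tau\ge k$, $z\in[0,1]^A$ and $\tau\ge0$. The optimum is $f$ by Lemma~\ref{lem:round}. Take for $u$ the cut variables of an optimal dual solution. The dual constraint of $\tau$ gives the first claim, and those of the arcs give the second.
\end{proof}

The next lemma says that arcs leaving the root are substitutes for each other.

\begin{lemma}\label{lem:root}
Take any rooted digraph with arc costs $\gamma\ge0$, and a point $z$ of its polytope $P$. Let $J$ be a set of arcs leaving the root, each with a discounted cost in $[0,\gamma_a]$. For $I\subseteq J$, let $\gamma^I$ be the costs with the arcs of $I$ discounted, and let $g(I)=\min_{y\in P}\gamma^I(y)$.
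\begin{enumerate}
\item[(a)] Some $y\in P$ has $y_a\le z_a$ for all arcs $a\notin I$ leaving the root, and $\gamma^I(y)\le\gamma(z)-(g(\emptyset)-g(I))$.
\item[(b)] If $I$ contains each $a\in J$ independently with probability at least $\lambda z_a$, then
$\E[g(\emptyset)-g(I)]\ge(1-e^{-\lambda})(g(\emptyset)-\gamma^J(z))$.
\end{enumerate}
\end{lemma}

\subsection{A Tree of Small Cuts}\label{sec:tree}

Let $w\ge0$ be edge weights such that every cut has weight at least $1$ and every vertex has weighted degree at most $3$. A vertex set is \emph{cohesive} if, in each partition of it into two nonempty parts, the edges between the parts weigh more than $1/20$. We view a laminar family as a tree and call its members \emph{nodes}. An edge is \emph{located} at the smallest node containing both its ends.

\begin{lemma}\label{lem:tree}
Let $C\ge3$ and $s=\lceil200C^2\rceil$. There is a laminar family that contains $V$ and all singletons, has $\{r\}$ as a child of $V$, and satisfies the following.
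\begin{enumerate}
\item[(a)] Every node $S$ is cohesive and has $d_w(S)\le3C$. The node $V$ has at most $7$ children.
\item[(b)] For every node $S$ and every $X$ with $d_w(X)\le C$, one of $X$ and $V\setminus X$ meets at most $s$ children of $S$.
\end{enumerate}
For fixed $C$ it can be computed in polynomial time.
\end{lemma}

\section{An Improved Algorithm for Bounded $k$}\label{sec:bounded}

In this section we prove the following. Section~\ref{sec:large} needs that $\eps_0$ is independent of $k$.

\begin{theorem}\label{thm:bounded}
There is an absolute constant $\eps_0>0$ such that, for every fixed $k$, weighted $k$-ECSS has a randomized polynomial-time algorithm with expected ratio $2-\eps_0$.
\end{theorem}

We use the absolute constants
\[
s=1800,\quad\Delta=(1+180(s+1)^2)^s,\quad D=901\Delta^3,\quad K=10^5D^2\Delta,\quad\eps=\eps_0=\tfrac1{200K}.
\]
The following three parameters affect only the running time:
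\[
\tau=\eps/(64D\Delta k),\qquad\eta=\tau^2,\qquad h=\lceil(2s+3)(16\Delta+2ks)/\eps\rceil.
\]
If $\min_Pc=0$ the problem is trivial. Otherwise scale the costs so that $\min_Pc=2$, and fix $u$ as in Lemma~\ref{lem:dual}. Then $OPT\ge1$. If $OPT>1+\eps$, completing $\emptyset$ gives ratio $2/(1+\eps)\le2-\eps$. Call a feasible $O\subseteq E$ \emph{cheap} if $c(O)\le1+\eps$.

\begin{lemma}\label{lem:oracle}
Let $x\in[0,1]^E$ have $c(x)\le1+\eps$ and $d_x(X)\ge k$ for all cuts. In polynomial time one can either return a feasible solution of expected cost at most $2-\eps$, or deterministically find a linear inequality that is violated by $x$ and satisfied by every cheap solution.
\end{lemma}

Theorem~\ref{thm:bounded} follows by running the ellipsoid method \cite{GLS88} on the convex hull of the cheap solutions. If this hull is nonempty, the first outcome occurs after polynomially many steps. We return the better of that solution and the completion of $\emptyset$. From now on we fix $x$ and write $d=d_x$.

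\subsection{Cells and Zones}

Let $\cT$ be the tree of Lemma~\ref{lem:tree} for $w=x/k$ and $C=3$. A cut is \emph{solid} if $d(X)<9k/4$ and both its sides are cohesive. Every other cut has $d(X)\ge1.9k$. The solid cuts can be listed in polynomial time \cite{NNI97}. Let $t(X)$ be the smallest node containing $X$.

\paragraph{Levels.} The \emph{classes} of a node $S$ are its children and $V\setminus S$. Two classes are \emph{adjacent} if the $x$-weight between them is at least $k/(20(s+1)^2)$. At most $\Delta$ classes lie within distance $s$ of a given one. If a cohesive set meets at most $s+1$ classes, these classes induce a connected graph.

Let $L_0=V\setminus S$. Let $L_{j+1}$ be the union of $L_j$ and all children joined to $L_j$ by $x$-weight at least $\eta$. The \emph{level} of a child is the first $j$ such that $L_j$ contains it, possibly $\infty$. The children of $V$ have level $1$ by convention. At most $(1+9k/\eta)^j$ children have level at most $j$, and levels of adjacent classes differ by at most $1$.

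Let $X$ be solid and meet $S$. Applying these remarks to the side given by Lemma~\ref{lem:tree}(b) shows:
\begin{itemize}
\item[($*$)] Either one side of $X$ meets only children of $S$ of level at most $s$, or $X\subseteq S$ and $X$ meets at most $s$ children, which are pairwise at distance less than $s$.
\end{itemize}

\paragraph{Cells.} A node $T\subseteq R$ is \emph{tied} to the node $R$ if $T=R$, or the $x$-weight between $T$ and $V\setminus R$ is at least $\eta$, or some solid $X\not\subseteq R$ splits $T$. The nodes tied to $R$ form a subtree with root $R$.

We partition $\cT$ into \emph{cells}. The node $V$ is a \emph{cell root}. The cell of a cell root $R$ consists of the nodes tied to it. The maximal remaining nodes below $R$ are the roots of its child cells. We write $R^\uparrow$ for the root of the parent cell, and measure \emph{depth} in the tree of cells. By ($*$), every child of level more than $s$ is a cell root.

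A solid cut $X$ has \emph{type I} if it meets at most $s$ children of $t(X)$ and one of them has level more than $2s$. These children are then cell roots, and we let $\cR(X)$ be the set of them. Otherwise $X$ has \emph{type II}. Then one of its sides meets only children of $t(X)$ of level at most $2s$, and $\cR(X)$ consists of the root of the cell of $t(X)$.

For a cell root $R$, let $N(R)$ contain the edges located in the cell of $R$ or in a child cell, and the edges between $R$ and $R^\uparrow\setminus R$. Each edge lies in at most $4$ such sets. Let $N^+(R)$ be the union of $N(R')$ over $R'=R$ and the cell roots $R'$ that are siblings of $R$ within distance $s$. Put $\omega(R)=2\sum_{e\in N^+(R)}c_ex_e$. Then $\sum_R\omega(R)\le16\Delta$.

\paragraph{Zones.} Choose $\ell\in\{3s+1,\dots,3s+h\}$ and a residue $o$ modulo $h$. A node is \emph{light} if its level exceeds $\ell$. The \emph{tops} are $V$, the light nodes, and the cell roots of depth $\equiv o$. The light children of one node form a \emph{zone}, called a \emph{hub}. Every other top is a zone by itself. The zone of a node is the zone of the smallest top containing it.

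An edge between two light siblings belongs to their hub. Any other edge belongs to the zone of the node where it is located. Let $E_B$ be the set of edges of zone $B$.

Let $\Lambda(V)=\emptyset$. If a cell root $R$ has level at least $\ell+2$, let $\Lambda(R)$ be the set of edges between $R$ and the set $L_\ell$ of its parent node. For any other cell root, let $\Lambda(R)$ be the set of edges between $R$ and $V\setminus R^\uparrow$. In all cases $x(\Lambda(R))<\eta$ and $\delta(R)\subseteq N(R)\cup\Lambda(R)$.

A cell root is \emph{unsafe} if its depth is $\equiv o$ or $o-1$, or its level is within $s$ of $\ell$. A cut is \emph{safe} if it is solid and $\cR(X)$ has no unsafe root. For random $(\ell,o)$, a root is unsafe with probability at most $(2s+3)/h$. So we can choose $(\ell,o)$ with
\begin{equation}\label{eq:shift}
\sum_{R\text{ unsafe}}\omega(R)+k\sum_{X\text{ solid, not safe}}u_X\le\eps.
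\end{equation}
The next lemma is proved in Appendix~\ref{app:bounded}.

\begin{lemma}\label{lem:zones}
Let $X$ be solid.
\begin{enumerate}
\item[(a)] For each $R\in\cR(X)$ we have $x(\delta(X)\setminus N^+(R))\le s\eta$.
\item[(b)] If $X$ is safe, then all $R\in\cR(X)$ have the same zone $B$, called the zone of $X$, and $\delta(X)\subseteq E_B\cup\bigcup_{R\in\cR(X)}\Lambda(R)$.
\end{enumerate}
\end{lemma}

In particular, a safe cut is contained in the union of at most $s$ tops of its zone.

\subsection{Patching the Fractional Solution}

For each top $T$ we define a function $\psi_T:V\to[0,5/9]$ and a \emph{vicinity} $U(T)$. If $T$ is not light, then $\psi_T$ equals $5/9$ on $T$ and $0$ elsewhere, and $U(T)=T$.

Now let $T$ be a light child of $S$. Consider the solid cuts that are contained in the union of at most $s$ light children of $S$, and give each the length $d(X)/k-1$. Let $\mathrm{dist}(v)$ be $0$ for $v\in T$. Otherwise let it be the least length of a chain of such cuts whose first member meets $T$ and whose last member contains $v$. Put
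\[
\psi_T(v)=\max\{0,\ \tfrac59-\tfrac49\,\mathrm{dist}(v)\}.
\]
Let $U(T)$ be the union of the light children of $S$ within distance $s$ of $T$.

\begin{claim}
The function $\psi_T$ vanishes outside $U(T)$.
\end{claim}
\begin{proof}
The node $S$ has more than $3s$ children. Indeed, either all levels $1,\dots,\ell$ occur, or $L_j=L_{j+1}$ for some $j<\ell$. In the second case more than $k/\eta$ children lie outside $L_j$, since their union has boundary at least $k$.

Take a chain of length less than $5/4$. The union of each prefix is cohesive, and has $d<9k/4$ by submodularity. By induction it meets at most $2s$ children, hence at most $s$ by Lemma~\ref{lem:tree}(b). These children induce a connected graph containing $T$.
\end{proof}

Two tops of one zone are \emph{close} if their vicinities intersect or are joined by $x$-weight more than $k/100$. Since $d(U(T))\le9\Delta k$, a top is close to at most $901\Delta^2$ tops. A \emph{site} is a set $\sigma=\{T,T'\}$ of close tops, where $T=T'$ is allowed. Put $U(\sigma)=U(T)\cup U(T')$ and $\psi_\sigma=\max\{\psi_T,\psi_{T'}\}$. Each vertex lies in the vicinities of at most $D$ sites of a given zone. For every safe cut $X$ of the zone of $\sigma$, the definition gives
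\begin{equation}\label{eq:lip}
\max_X\psi_\sigma-\min_X\psi_\sigma\le\tfrac49\,(d(X)/k-1).
\end{equation}

Let $\sigma$ be a site of zone $B$. For an arc $a$ with head $v$, put $\phi^\sigma_a=\psi_\sigma(v)$ if the edge of $a$ is in $E_B$, and $\phi^\sigma_a=0$ otherwise. Let $\omega_\sigma=\sum_a\phi^\sigma_ac_a\vec x_a$.

For a cell root $R\subseteq U(\sigma)$ of zone $B$, let $\Lambda_\sigma(R)$ contain all arcs of the edges in $\Lambda(R)$. For any other cell root, let it contain those arcs of $\Lambda(R)$ that have $\phi^\sigma_a>0$. Define
\[
\pi^\sigma_a=\frac1\tau\sum_{R:\ a\in\Lambda_\sigma(R)}\omega(R),\qquad
\gamma^{\sigma,F}_a=\phi^\sigma_a(c_F)_a+\pi^\sigma_a,\qquad\gamma^\sigma=\gamma^{\sigma,\emptyset}.
\]
A pair $(a,R)$ is counted by at most $2D$ sites, so
\begin{equation}\label{eq:price}
\sum_\sigma\pi^\sigma(\vec x)\le(4D\eta/\tau)\cdot16\Delta\le\eps.
\end{equation}

A \emph{patch} for $\sigma$ is a vector $y^\sigma\in[0,1]^A$ with $\rho_{y^\sigma}(X)\ge k$ for all cuts $X\subseteq U(\sigma)$. Let $\Sigma$ be a set of sites with patches, such that sites of the same zone have disjoint vicinities. Each arc then has $\phi^\sigma_a>0$ for at most one $\sigma\in\Sigma$. Start from
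\[
z_a=\vec x_a+\sum_{\sigma\in\Sigma}\phi^\sigma_a(y^\sigma_a-\vec x_a).
\]
\emph{Mark} a cell root $R$ if it is unsafe or if $y^\sigma(\Lambda_\sigma(R))\ge\tau$ for some $\sigma\in\Sigma$. For each marked $R$, raise $z$ to at least $\vec x$ on the arcs of $N^+(R)$. Then $\frac49\vec x\le z\le1$. By \eqref{eq:shift} and the choice of $\pi$, for every $F\subseteq E$,
\begin{equation}\label{eq:cost}
c_F(z)\le2+3\eps+\sum_{\sigma\in\Sigma}\big(\gamma^{\sigma,F}(y^\sigma)-\omega_\sigma\big).
\end{equation}
The patches are \emph{spread} if, for all distinct $\sigma,\sigma'\in\Sigma$ of one zone, the arcs from $U(\sigma')$ to $U(\sigma)$ have $y^\sigma$-value at most $0.6k$.

\begin{lemma}\label{lem:patch}
Every solid cut has $\rho_z(X)\ge k-\eps$. If the patches are spread, this holds for every cut.
\end{lemma}
\begin{proof}
Call a solid cut \emph{restored} if $\cR(X)$ has a marked root. Such a cut has $\rho_z(X)\ge k-s\eta$ by Lemma~\ref{lem:zones}(a).

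Any other solid cut $X$ is safe, say of zone $B$. Among the sites of $\Sigma$ in zone $B$, let $\sigma$ maximize $M=\max_X\psi_\sigma$, and let $\mu=\min_X\psi_\sigma$. If there is no such site, put $M=\mu=0$. By \eqref{eq:lip},
\begin{equation}\label{eq:key}
(1-M)\,d(X)+\mu k\ge k.
\end{equation}
The arcs of $E_B$ entering $X$ keep at least a $1-M$ fraction of $\vec x$, and the other arcs entering $X$ have $\vec x$-value at most $s\eta$. If $\mu>0$, then $X\subseteq U(\sigma)$ and $y^\sigma$ covers $X$. At most $s\tau$ of this coverage lies outside $E_B$, because no root of $\cR(X)$ is marked. Thus $\rho_z(X)\ge(1-M)d(X)+\mu k-2s\tau\ge k-\eps$.

Cuts with $d(X)\ge9k/4$ are covered by $\frac49\vec x$. Any remaining cut $X$ has a side that is not cohesive. So either $X=X_1\cup X_2$ for disjoint cuts $X_1,X_2$, or $X=X_1\setminus X_2$ for cuts $X_2\subset X_1$, where in both cases $x(\delta(X_1)\cap\delta(X_2))\le k/20$. Each $X_i$ has $d(X_i)<1.35k$, so it is solid. If one of them is restored, then $\rho_z(X)\ge0.95k-s\eta+\frac49\cdot0.95k\ge k$.

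Otherwise define $B_i,\sigma_i,M_i,\mu_i$ for $X_i$ as above. Call $i$ \emph{admissible} if $X$ is the union or $i=1$. We claim that, for some admissible $i$, the patches add at least $\mu_i(0.4k-2s\tau)$ to $\rho_z(X)$. This is trivial if some admissible $i$ has $\mu_i=0$. If not, there are three cases.
\begin{itemize}
\item $B_1\ne B_2$. The patch of $\sigma_1$ covers $X_1$ with at least $k-s\tau$ on $E_{B_1}$. Those of these arcs whose edges are in $\delta(X_2)$ lie in sets $\Lambda_{\sigma_1}(R)$ with $R\in\cR(X_2)$. So they carry at most $s\tau$, and the rest enter $X$.
\item $B_1=B_2$, and $X$ is the difference or $\sigma_1=\sigma_2$. Then $X_1\cup X_2\subseteq U(\sigma_1)$, and the patch covers $X$ itself with at least $k-2s\tau$ on $E_{B_1}$. Take the admissible $i$ with the smaller $\mu_i$.
\item $B_1=B_2$, $X$ is the union and $\sigma_1\ne\sigma_2$. The patch of $\sigma_1$ covers $X_1$ with at least $k-s\tau$ on $E_{B_1}$. At most $0.6k$ of this comes from $X_2\subseteq U(\sigma_2)$.
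\end{itemize}
We add what remains of $\vec x$ on $\delta(X_1)$ and $\delta(X_2)$, and use \eqref{eq:key}:
\[
\rho_z(X)\ge k-\tfrac k{20}-\tfrac59\cdot0.6k-3s\tau+\tfrac49\cdot0.95k\ge k.\qedhere
\]
\end{proof}

Define the \emph{value} of $F$ and a family of spread patches as $c(F)+\sum_{\sigma\in\Sigma}(\gamma^{\sigma,F}(y^\sigma)-\omega_\sigma)$. Suppose the expected value is at most $-8\eps$. By \eqref{eq:cost} and Lemmas~\ref{lem:round} and~\ref{lem:patch}, completing $F$ then costs at most $(2-5\eps)/(1-\eps)\le2-\eps$ in expectation.

Call an edge \emph{remote} if it joins two tops of a hub that are not close. We prove Lemma~\ref{lem:oracle} in two cases, according to the \emph{$x$-cost} $\sum_ec_ex_e$ of the remote edges.

\subsection{Remote Edges of $x$-Cost at Least $1/2$}

Select each light top independently with probability $1/(4D)$, and keep it if no other selected top is close to it. Let $\Sigma$ consist of the sites $\{T\}$ for kept tops $T$. Let $J$ be the set of remote edges between kept tops, and let $m$ be its $x$-cost. Both tops of a remote edge are kept with probability at least $1/(32D^2)$, so $\E[m]\ge1/(64D^2)$. Condition on $\Sigma$.

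For $I\subseteq J$, let $g(I)=\sum_{\sigma\in\Sigma}\min_y\gamma^{\sigma,I}(y)$, where $y$ ranges over the patches of $\sigma$. Each summand is a problem as in Lemma~\ref{lem:root}, with $V\setminus U(\sigma)$ contracted to the root. An edge of $J$ affects two different summands, through one arc in each. Let $\Omega=\sum_{\sigma\in\Sigma}\omega_\sigma$.

First we show that $g(\emptyset)\ge\Omega-7\eps$. Build $z$ from patches attaining $g(\emptyset)$. The vector $(\vec x+z)/2$ covers solid cuts up to an error of $\eps/2$. It covers all other cuts because $\frac{13}{18}\cdot1.9>1$. So it costs at least $2-\eps$ by Lemma~\ref{lem:round}, and the bound follows from \eqref{eq:cost}.

Let $F_0$ contain each $e\in J$ independently with probability $x_e/100$. By \eqref{eq:price}, $\sum_{\sigma\in\Sigma}\gamma^{\sigma,J}(\vec x)\le\Omega+\eps-\frac{10}9m$. Hence Lemma~\ref{lem:root}(b) gives
\[
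\E[g(\emptyset)-g(F_0)]\ge(1-e^{-0.01})\left(\tfrac{10}9m-8\eps\right)\ge0.01105\,m-\eps.
\]
Obtain $F$ from $F_0$ by deleting all edges between any two tops that are joined by more than $k/2$ edges of $F_0$. By Markov's inequality, a sampled edge is deleted with probability at most $10^{-4}k/\lfloor k/2\rfloor\le3\cdot10^{-4}$. Deleting $e$ raises $g$ by at most $\frac{10}9c_e$. So $\E[g(\emptyset)-g(F)]\ge0.011\,m-\eps$, while $\E[c(F)]\le0.01\,m$.

Now take the patches of Lemma~\ref{lem:root}(a). They are spread, since $k/100+k/2\le0.6k$. Their expected value is at most $2\eps-0.001\,\E[m]\le-8\eps$. So we return the completion of $F$.

\subsection{Remote Edges of $x$-Cost Less Than $1/2$}

Here we compute patches that compete with every cheap solution $O$. We first specify which edges of $O$ they must capture.

Each safe cut $X$ gets a \emph{certificate}, which is a family of vertex sets. If $X$ meets several tops of its zone, the certificate consists of $X$ and these tops.

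Otherwise $X$ lies in one top $T$ of its zone. Let $T=R_0\supsetneq\dots\supsetneq R_j$ be the roots of the cells on the way from $T$ to $t(X)$. None of $R_1,\dots,R_j$ is a top, so $j<h$. Let $S_i$ be the parent node of $R_{i+1}$, and let $S_j=t(X)$. If $S_i$ is tied to $R_i$ only through a solid cut, fix such a cut $W_i$. The certificate consists of $X$, all $R_i$, $S_i$ and $W_i$, and the children of $S_j$ that are not light.

A certificate has at most $n_1=3h+s+1+(1+9k/\eta)^{3s+h}$ members, each with $d\le9k$. Let $q=\lceil900k^2n_1\rceil$. For a safe cut $X$ put
\[
\xi_X(O)=\sum_{R\in\cR(X)}|O\cap\Lambda(R)|+\frac1q\sum_{Y\text{ in the certificate}}d_O(Y),
\]
and put $\xi_X(O)=1$ for every other cut. Each $\xi_X$ is affine in $O$. Call $X$ \emph{good} if $\xi_X(O)<1$, and call an edge of $O$ good if it is in $\delta(X)$ for a good $X$. Such an edge belongs to the zone of $X$. Lemma~\ref{lem:dual}, applied to the arcs of the good edges, gives
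\begin{equation}\label{eq:good}
c(\text{good edges})\ge1-\frac k2\sum_Xu_X\xi_X(O).
\end{equation}

For a site $\sigma=\{T\}$, let $F^*_\sigma$ be the set of good edges of its zone with both ends in $T$. For $\sigma=\{T,T'\}$ with $T\neq T'$, let it be the set of good edges between $T$ and $T'$. Every good edge that is not remote lies in some $F^*_\sigma$.

A set $F^*\subseteq O$ is \emph{$Q$-simple} if there is a laminar family containing $V$ with two properties. Each member has at most $Q$ children and satisfies $d_x,d_O\le Q$. Each edge of $F^*$ is in $\delta(S)$ for some member $S$. The next two lemmas are proved in Appendix~\ref{app:bounded}.

\begin{lemma}\label{lem:simple}
There is a constant $Q=Q(k)$ such that $F^*_\sigma$ is $Q$-simple for every feasible $O$ and every site $\sigma$.
\end{lemma}

\begin{lemma}\label{lem:dp}
Fix $k$ and $Q$. Given arc costs $\gamma\ge0$ and edge bonuses $b\ge0$, one can compute in polynomial time $y\in P$ and $F\subseteq E$, with $y=1$ on the arcs of $F$, such that $\gamma(y)-b(F)\le\gamma(\vec O)-b(F^*)$ for every feasible $O$ and every $Q$-simple $F^*\subseteq O$.
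\end{lemma}

We color the sites with $K$ colors, so that sites of one zone with intersecting vicinities get different colors. Let $\kappa^\sigma_a=2\omega_\sigma/k$ if $a$ enters $U(\sigma)$ from the vicinity of another site of the same zone and color. Let $\kappa^\sigma_a=0$ otherwise.

Color greedily, always choosing an allowed color that increases $\sum_\sigma\kappa^\sigma(\vec x)$ least. At least $K/2$ colors are allowed at each step. Since $\sum_\sigma\omega_\sigma\le4D$ and $d(U(\sigma))\le18\Delta k$,
\[
\sum_\sigma\kappa^\sigma(\vec x)\le\frac2K\cdot\frac2k\cdot4D\cdot D\cdot18\Delta k\le0.003.
\]

For each site, apply Lemma~\ref{lem:dp} with the costs $\gamma^\sigma+\kappa^\sigma$. The bonus is $b^\sigma_e=c_e/9$ if both arcs of $e$ have $\phi^\sigma=5/9$, and $0$ otherwise. Let $(y^\sigma,F_\sigma)$ be the output, with the edges of bonus $0$ dropped. Put
\[
\val(\sigma)=(\gamma^\sigma+\kappa^\sigma)(y^\sigma)-b^\sigma(F_\sigma)-\omega_\sigma,\qquad\Psi=\sum_\sigma\min\{0,\val(\sigma)\}.
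\]
If $\val(\sigma)<0$ then $\kappa^\sigma(y^\sigma)<\omega_\sigma$. So the sites of one color with negative $\val$ have spread patches. With $F=\bigcup F_\sigma$, their value is at most the sum of their $\val(\sigma)$.

\emph{If $\Psi\le-0.04$}, some color has value at most $-0.04/K=-8\eps$. We return the completion of its set $F$.

\emph{If $\Psi>-0.04$}, consider the affine function
\[
\Phi(O)=\sum_\sigma\big((\gamma^\sigma+\kappa^\sigma)(\vec O)-\omega_\sigma\big)-\frac19\Big(1-\frac k2\sum_Xu_X\xi_X(O)-c(O\cap\text{remote})\Big).
\]
By \eqref{eq:good} and Lemmas~\ref{lem:simple} and~\ref{lem:dp}, every feasible $O$ satisfies $\Phi(O)\ge\Psi$.

We now evaluate $\Phi$ at $x$. Lemma~\ref{lem:dual} gives $\sum_Xu_X(d(X)-k)\le2\eps$, so the cuts that are not solid have $k\sum u_X\le3\eps$. Together with \eqref{eq:shift} and $\sum_Xu_X\le2$, this yields
\[
\frac k2\sum_Xu_X\xi_X(x)\le2\eps+k\,(s\eta+9kn_1/q)\le0.1.
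\]
Hence $\Phi(x)\le\eps+0.003-0.4/9\le-0.04<\Psi$, and we return the inequality $\Phi\ge\Psi$. This proves Lemma~\ref{lem:oracle} and Theorem~\ref{thm:bounded}.

\section{From Bounded $k$ to Arbitrary $k$}\label{sec:large}

We choose new parameters:
\[
\eps=\eps_0/20,\qquad h=\lceil1000/\eps\rceil,\qquad\eta=1/h.
\]
In Sections~\ref{sec:layers}--\ref{sec:far} we are given a set $E_0$ of edges already bought, which contains the zero-cost path edges. We call the edges of $L=E\setminus E_0$ \emph{links}. We are also given $x\in[0,0.9]^L$ with $c(x)\le1$ such that $E_0+x$ has value at least $k$ on every cut. The \emph{deficiency} of $X$ is $p(X)=k-d_{E_0}(X)$.

Fix a constant $R\ge1$ and let $Q=(2h+1)R$. We assume that $k$ is large enough in terms of $R$ and $h$; in particular $k\ge100Q$.

\subsection{Layers of Narrow Cuts}\label{sec:layers}

Give weight $1$ to the edges of $E_0$ and weight $2x_e$ to each link $e$. The \emph{slack} $\slk(X)$ is the weight of $\delta(X)$ minus $k$, so $\slk(X)\ge d_x(X)\ge0$. A cut is \emph{narrow} if $\slk(X)\le R$. The narrow cuts can be listed in polynomial time \cite{NNI97}. A cut that is not narrow and has $p(X)\ge0$ satisfies $d_x(X)>R/2$.

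We use four facts about nonempty proper subsets of $V$.
\begin{itemize}
\item[(F1)] If $X\cap Y\ne\emptyset$ and $X\cup Y\ne V$, then $X\cap Y$ and $X\cup Y$ have slack at most $\slk(X)+\slk(Y)$. If $X$ and $Y$ are crossing cuts, so does $X\setminus Y$.
\item[(F2)] In any partition of $X$ into two nonempty parts, the edges between the parts weigh at least $(k-\slk(X))/2$.
\item[(F3)] If three sets have a common vertex, and each has a vertex in neither of the other two, then their slacks sum to at least $k$.
\item[(F4)] Let $i\in\{1,2\}$ and $\slk(Y)\le4Q$. If a family of narrow cuts covers each vertex of the cut $Y$ at most $i$ times, then at most $2i$ of its members cross $Y$.
\end{itemize}
Facts (F1) and (F2) are standard uncrossing. For (F3), an edge-by-edge check shows that the three boundaries together weigh at least as much as the boundaries of the common part and of the three private parts. For (F4), by (F2) each crossing member contains the inner ends of edges of $\delta(Y)$ of weight at least $(k-R)/2$.

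Consider cuts of slack at most $3Q$. By (F3), the union of any number of them with a common vertex is the union of two of them. By (F3) for the complements, any intersection of them is the intersection of two of them.

Let $\cK_j=\emptyset$ for $j\le0$. Let $A_j$ be the set of link arcs entering a cut of $\cK_j$. Obtain $\cK_{j+1}$ from $\cK_j$ by adding each narrow cut that crosses a member of $\cK_j$, or is entered by arcs of $A_j$ of $\vec x$-value at least $\eta$. If this adds nothing, add one inclusion-maximal remaining narrow cut, called a \emph{seed}. The \emph{layer} of a narrow cut is the first $j$ such that $\cK_j$ contains it. The layer of an arc is the first $j$ such that $A_j$ contains it, if there is one.

Each $\cK_j$ is closed under narrow supersets. This is clear for a seed. Otherwise let $X'\supset X$, where $X$ is added in step $j+1$, and suppose that $X'\notin\cK_j$ crosses no member of $\cK_j$. Then $X'$ lies inside every member of $\cK_j$ that it meets. So $X$ crosses no member either, and the arcs of $A_j$ that enter $X$ also enter $X'$. Thus $X'$ is added too. We conclude:
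\begin{itemize}
\item[(L)] If $X$ has layer at least $j+2$, then every member of $\cK_j$ that meets $X$ contains $X$, and the arcs of $A_j$ entering $X$ have $\vec x$-value less than $\eta$.
\end{itemize}

The next lemma says that the layers spread slowly.

\begin{lemma}\label{lem:spread}
Let $Z$ be $V$ or a cut of slack at most $4Q$. Let $\cG$ be a family of narrow cuts that meet $Z$ and do not contain it. Suppose that whenever a narrow cut $Y$ meets some $X\in\cG$ with $X\subseteq Z$, we have $Y\in\cG$, $Y\supseteq Z$ or $Y\subseteq X$. If $\cG\cap\cK_j=\emptyset$, then the union of $\cG\cap\cK_{j+h+2}$ is the union of at most $n_2$ of its members, where $n_2$ depends only on $R$ and $h$.
\end{lemma}
\begin{proof}
We construct inclusion-minimal subfamilies $\cC_i\subseteq\cG\cap\cK_i$ with the same union as $\cG\cap\cK_i$. Choose $\cC_{i+1}$ among $\cC_i$ and the new cuts that lie in no member of $\cC_i$. By (F3), it covers each vertex at most twice.

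Let $X\in\cC_{i+1}$ be new and not a seed. If $X$ meets a member of $\cC_i$, it crosses that member, as $\cK_i$ is closed under supersets. If $X\not\subseteq Z$, it crosses $Z$. By (F4), at most $4|\cC_i|+4$ cuts are of these two kinds.

Otherwise every member of $\cK_i$ that meets $X$ contains $Z$. So $X$ is entered by arcs of $\vec x$-value at least $\eta$ that also enter $Z$. There are at most $8Q/\eta$ such cuts. Hence $|\cC_{i+1}|\le5|\cC_i|+5+8Q/\eta$.
\end{proof}

Choose a residue $o$ modulo $h$, and \emph{remove} the cuts of layer $\equiv o$. The remaining narrow cuts form \emph{bands} of $h-1$ consecutive layers, and cuts of different bands do not cross. By (L), the vector $\vec x/(1-\eta)$, restricted to the arcs of layers $\equiv o-1$ and $\equiv o$, covers the deficiency of every removed cut. For a suitable $o$, this vector costs at most $5\eta$.

\subsection{A Reduction to Bounded $k$}\label{sec:ring}

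\begin{lemma}\label{lem:order}
There is a cyclic order of $V$, computable in polynomial time, in which every narrow cut that is not removed is an interval.
\end{lemma}
\begin{proof}
By the theorem of Fulkerson and Gross \cite{FG65}, a family has such an order if each component of its crossing graph has one, and the order can then be found efficiently. So let $\cK$ be a component, with at least two members, of the cuts that are not removed. Its layers lie in an interval $[j,j+h]$. Let $\cC\supseteq\cK$ be its component among all narrow cuts.

The \emph{atoms} of $\cC$ are the maximal sets that no member splits. A narrow cut outside $\cC$ has a side inside an atom. Indeed, each member of $\cC$ splits just one of its sides, and crossing members split the same side.

We use the polygon representation of cuts of weight less than $6/5$ times the minimum \cite{B95,BG08}, with chords that share an endpoint moved slightly apart. It draws the atoms as points of a closed disc and the members of $\cC$ as chords. Each chord separates the atoms as its cut does. Whenever two chords cross, each of the four circular segments of the boundary between their endpoints contains an atom.

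For an atom $w$, call the side of a chord that avoids $w$ its \emph{cap}. Suppose that, for every interior atom $w$, the caps of $\cK$ miss some point of the circle. Moving each $w$ to its point gives the desired order. So assume that the caps of $\cK$ cover the circle for some $w$. We bound the size of a smallest cover of the circle by caps of $\cC$ in two ways.

\emph{Lower bound.} A minimal cover has $t\ge3$ caps, since all of them avoid $w$. Cyclically consecutive caps have crossing chords, and share a boundary atom that lies in no other cap. Apply (F3) to the complements of the first cap, the second cap, and the union of the others. By (F1) we get $tR\ge k$.

\emph{Upper bound.} Let $\cY$ consist of the members of $\cC$ that contain $w$, and the narrow cuts whose complement lies in the atom of $r$. Let $Z$ be their intersection, or $V$ if $\cY=\emptyset$. If $Z\ne V$, then $Z=Y_1\cap Y_2$ is a nonempty intersection of two of them. Let $\cG$ consist of the members of $\cC\setminus\cY$ that meet $Z$. None of them contains $Z$, because $Z$ contains $w$, or else $w$ is the atom of $r$ and $Z$ contains all other atoms. The condition on $Y$ in Lemma~\ref{lem:spread} holds by the description of the cuts outside $\cC$.

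Suppose that $Y\in\cG\cap\cK_{j-2}$. It crosses no member of $\cK$, so it lies in the cap of some $X\in\cK$. If this cap is $X$, we contradict closure under supersets. Otherwise $X\in\cY$, and $Y$ misses $Z$. So $\cG\cap\cK_{j-2}=\emptyset$.

Consider a boundary atom other than that of $r$. If it lies in $Z$, it lies in a member of $\cG\cap\cK$. If not, it lies in the cap of some $Y_i\in\cC$. By Lemma~\ref{lem:spread}, $n_2+3$ caps therefore cover all boundary atoms. Each gap they leave on the circle contains no atom, so it meets at most three caps of a minimal cover by $\cK$. Hence $4(n_2+3)$ caps cover the circle. For large $k$ this contradicts the lower bound.
\end{proof}

\begin{lemma}\label{lem:compress}
Suppose that $p(X)\le a$ for all cuts, where $a\ge1$ is an integer, and fix a cyclic order of $V$. One can compute a multigraph $G'$ on $V$ and $k'\le6a+3$ such that, for $H\subseteq L$, the graph $G'+H$ is $k'$-edge-connected if and only if $d_H(X)\ge p(X)$ for every interval $X$.
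\end{lemma}
\begin{proof}
Let the order be $v_1,\dots,v_n$, and let point $i$ lie between $v_i$ and $v_{i+1}$. Choose $k_1\in\{2a,2a+1\}$ with the parity of $k$. For points $i\ne j$ bounding the interval $X$, put $\mu(i,j)=k_1-p(X)\ge k_1-a>0$.

By submodularity, the sum of $\mu$ over two crossing chords is at least its sum over either pair of opposite sides of their quadrilateral. The shortest-path metric $\mu^*$ of $\mu$ inherits this property. Indeed, shortest paths between interleaved pairs share a point or contain crossing chords, and can be reconnected there. So $\mu^*$ is a Kalmanson metric (see \cite{CF98}), and the numbers
\[
w(v_i,v_j)=\tfrac12\big(\mu^*(i,j)+\mu^*(i-1,j-1)-\mu^*(i-1,j)-\mu^*(i,j-1)\big)
\]
are nonnegative. They are integers, because $\mu^*(i,j)\equiv d_{E_0}(X)\pmod2$ and cut parities add up.

The linear map from edge weights to interval cut values has this formula as a left inverse, and both spaces have dimension $\binom n2$. So $d_w(X)=\mu^*(i,j)$ for every interval.

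A path with two or more chords has length at least $k_1$. Hence $\max\{0,k_1-\mu^*(i,j)\}=\max\{0,p(X)\}$. Let $G'$ consist of $w$ and $k_1$ copies of the cycle $v_1\dots v_n$, and let $k'=3k_1$. Intervals have the same positive deficiencies as before. Every other cut contains at least $4k_1$ edges.
\end{proof}

\begin{corollary}\label{cor:gap}
If $p(X)\le a$ for all cuts, where $a$ is a constant and $k$ is large enough, then one can extend $E_0$ to a feasible solution at expected cost at most $(2-\eps_0)OPT+9\eta$.
\end{corollary}
\begin{proof}
Take $R=a/\eta$ and the order of Lemma~\ref{lem:order}. Apply Theorem~\ref{thm:bounded} to the instance of Lemma~\ref{lem:compress}, with $G'$ free, and buy the resulting links. The optimum of that instance is at most $OPT$. Each cut that is still deficient is removed or is not narrow. The first kind is covered at cost $5\eta$. The second kind is covered by $2\eta\vec x$. So completing costs at most $9\eta$.
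\end{proof}

\subsection{Far Links}\label{sec:far}

A link is \emph{near} if it has an arc of some layer $j$, and its two ends lie in the union of a chain of at most $2h+1$ narrow cuts of layers at least $j-h$. This union has slack at most $Q$. All other links are \emph{far}. We show that near links matter little for connectivity, and that far links are worth sampling.

\begin{lemma}\label{lem:far}
Let $L'\subseteq L$, and suppose that $E_0+x|_{L'}$ has value at least $k-a$ on every cut. After the near links are deleted from $L'$, it has value at least $k-2a-2n_2R-5Q$ on every cut.
\end{lemma}
\begin{proof}
Call a cut \emph{tame} if its slack is at most $Q$. We start with the following bound.
\begin{itemize}
\item[($\dagger$)] Let $Z$ be a cut of slack at most $4Q$, and let $J$ be a set of near links inside $Z$. If every tame cut containing both ends of a link of $J$ contains $Z$, then $x(J)\le n_2R$.
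\end{itemize}
Choose for each link of $J$ an arc that witnesses nearness, and let $j$ be the largest layer of these arcs. The chain of an arc of layer $j$ covers $Z$. By (L), a member of $\cK_{j-h-2}$ that meets $Z$ contains the whole chain, and hence $Z$.

Apply Lemma~\ref{lem:spread} to the family $\cG$ of all narrow cuts that meet $Z$ without containing it. Each chosen arc enters a member of $\cG\cap\cK_j$, so its head lies in one of $n_2$ members of $\cG$. That member cannot contain the tail. This proves ($\dagger$).

Now fix a cut $W$. Say that a set is \emph{split} if $W$ splits it. If no tame cut is split, then $\delta(W)$ has no near link and we are done.

Let $Z_0$ be any split cut of slack at most $3Q$. Let $Z$ be a minimal split set among $Z_0$ and its intersections with families of tame cuts. Then $\slk(Z)\le\slk(Z_0)+Q$ or $\slk(Z)\le2Q$. By minimality, ($\dagger$) applies to the near links of $\delta(W)$ inside $Z$. Both parts of $Z$ have boundary at least $k-a$ in $E_0+x|_{L'}$. So the edges of $\delta(W)$ inside $Z$ that survive the deletion have value at least
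\[
\beta=k/2-a-2Q-n_2R.
\]

Do this for a tame split cut $Z_0$, so that $\slk(Z)\le2Q$. If $W\subseteq Z$, the near links in $\delta(W)$ have value at most $n_2R+2Q$, and we are done. Otherwise let $U$ be maximal among $Z$ and the tame supersets of $Z$ that do not contain $W$. It suffices to find surviving value $\beta-Q$ in $\delta(W)$ outside $U$.

Suppose that $X\setminus U$ is split for some tame $X\not\supseteq U$. This set has slack at most $3Q$, so we repeat the argument above with $Z_0=X\setminus U$.

Otherwise, every tame cut that contains both ends of an edge of $\delta(W)$ outside $U$ is a proper superset of $U$. By maximality, all tame proper supersets of $U$ contain $W$. If there are any, let $Z'$ be their intersection. The near links of $\delta(W)$ outside $U$ either lie inside $Z'$, where ($\dagger$) applies, or lie in $\delta(Z')$. So their value is at most $n_2R+2Q$. Finally, $V\setminus U$ is split, so the edges of $\delta(W)$ outside $U$ have value at least $k/2-a-Q$ before the deletion.
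\end{proof}

\begin{lemma}\label{lem:harvest}
Let $J$ be a set of far links. Let $F\subseteq L$ contain each $e\in J$ independently with probability at least $x_e$. There is $z\in[0,1]^A$, depending on $F$, that covers every narrow cut by at least $k$ and satisfies
\[
\E[c_{E_0\cup F}(z)]\le2c(x)-2(1-1/e)\,c(x|_J)+40\eta.
\]
\end{lemma}
\begin{proof}
Set $z=1$ on the arcs of $E_0\cup F$, and cover the removed cuts at cost $5\eta$. Consider the band with cuts of layers $j+1,\dots,j+h-1$. Its \emph{own} arcs are those of layers $j,\dots,j+h-1$, and its \emph{early} arcs are those of $A_{j-1}$. Every link arc entering a cut of the band is own or early.

\emph{Cutting the band into clusters.} Take a component of the intersection graph of the band's cuts. Among its maximal cuts, choose a minimal connected subfamily with the same union. By (F3), it covers each vertex at most twice. By (F4), each member meets at most two others. So the members form a path or a cycle $Y_1,\dots,Y_t$, which we regard as cyclically ordered in both cases.

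By (F4), a cut $X$ of the component meets at most six members. They are cyclically consecutive. To see this, note that a member with two neighbors sends weight at most $2R$ to the outside of these neighbors, by (F2). If the members met by $X$ were not consecutive, then $X$ would have a partition of weight at most $12R$, contrary to (F2).

If $t>2h$, choose every $h$-th member, with one gap shorter than $2h$, after a random rotation. Discard the cuts of the band that meet a chosen member. An own arc enters a discarded cut with probability at most $11/h$. By (L), $\vec x/(1-\eta)$ on these own arcs covers the discarded cuts. For a suitable choice, this costs at most $25\eta$ over all bands.

The \emph{clusters} are the components of the intersection graph of the cuts that remain in a band. Any two vertices of a cluster lie in a chain of at most $2h+1$ cuts of the band. So a far link with an own arc does not have both ends in one cluster. Assign each own arc to the cluster, if any, one of whose cuts it enters. Every arc is assigned at most once.

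\emph{One directed problem per cluster.} Start from the digraph $(V,A)$, and move to $r$ the tail of each assigned arc of $J$. The point $\vec E_0+\vec x$ remains feasible. An assigned arc keeps its cost, which is discounted to $0$ if its edge is in $F\cap J$.

For an early arc $a$, consider the vector $\vec x/(1-\eta)$ on the assigned arcs that enter some cut of the cluster together with $a$. The cost of $a$ is the cost of this vector. All other arcs are free.

Take an optimal integral solution. Set $z=1$ on the assigned arcs it uses, and raise $z$ to the vector of each early arc it uses. A moved arc with head in a cut of the cluster really enters that cut. So each cut of the cluster is covered by the solution, or else, by (L), by the vector of an early arc.

\emph{Cost.} Fix an assigned arc $b$. The cuts of the cluster that contain its head have the same union as two of them. By (L), an early arc that enters any of these cuts enters one of the two. So the early arcs whose cost involves $b$ have $\vec x$-value less than $2\eta$. Hence $\vec x$ pays at most $5\eta$ for early arcs over all clusters.

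The two arcs of a link of $J$ are never assigned to the same cluster. So Lemma~\ref{lem:root}(b) applies to each cluster with $\lambda=1$. The expected optimum is at most the cost of $\vec x$, minus $1-1/e$ times the cost of $\vec x$ on the moved arcs. Unassigned arcs are not charged in any cluster. Summing proves the lemma.
\end{proof}

Cuts of large deficiency are handled by the sample itself. A union bound over them would need deficiency $\Omega(\log|V|)$. The next lemma, proved in Appendix~\ref{app:sample}, needs only a constant.

\begin{lemma}\label{lem:sample}
There is a constant $M_0$, depending only on $\eta$, with the following property. Let $L'$ and $a$ be as in Lemma~\ref{lem:far}. Let $F$ contain each $e\in L'$ independently with probability $(1+4\eta)x_e$. Then there is $y\in[0,1]^L$, depending on $F$, with $\E[c(y)]\le3\eta$, such that $\max\{F,y\}$ has value at least $p(X)$ on every cut $X$ with $p(X)\ge\max\{M_0,a/\eta\}$.
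\end{lemma}

\subsection{Analysis of the Approximation Factor}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Solve the cut LP, which minimizes $c(x)$ over $x\in[0,1]^E$ with $d_x(X)\ge k$ for all cuts. Take $x=1$ on edges of cost $0$. If the optimum is $0$, complete $\emptyset$. Otherwise scale so that $c(x)=1\le OPT$.

Let $E_0=\{e:x_e\ge0.9\}$. Then $c(E_0)\le\frac{10}9c(x|_{E_0})$. If $c(x|_{E_0})\ge\eps$, completing $E_0$ costs at most $2-\frac89\eps$. So assume $c(E_0)\le\frac{10}9\eps$.

Let $t=\lceil100/\eps\rceil$, $J_0=L$ and $a_0=0$. For $j=1,\dots,t$, choose $R_j$ with $\eta R_j\ge\max\{M_0,a_{j-1}/\eta\}$. Let $J_j$ consist of the links of $J_{j-1}$ that are far for $R=R_j$. By Lemma~\ref{lem:far}, there is an integer $a_j\ge1$ such that $E_0+x|_{J_j}$ has value at least $k-a_j$ on every cut.

All $R_j$ and $a_j$ are absolute constants. So there is an absolute constant $k_0$ such that every $k\ge k_0$ is large enough for all the lemmas we use. For $k<k_0$ we apply Theorem~\ref{thm:bounded}. Let $k\ge k_0$.

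\emph{Case 1: $c(x|_{J_t})\le\eps$.} By Lemma~\ref{lem:round}, applied with $k-a_t$ in place of $k$, we can make $E_0$ $(k-a_t)$-edge-connected at cost at most $2\eps$. Add the purchased links to $E_0$ and apply Corollary~\ref{cor:gap}. The expected total cost is at most
\[
\tfrac{10}9\eps+2\eps+(2-\eps_0)OPT+9\eta\le(2-\eps_0+4\eps)OPT.
\]

\emph{Case 2: $c(x|_{J_t})>\eps$.} Choose $j$ with $c(x|_{J_{j-1}\setminus J_j})\le1/t$, and let $m=c(x|_{J_j})>\eps$. Let $F$ contain each $e\in J_{j-1}$ independently with probability $(1+4\eta)x_e$. We return the completion of $E_0\cup F$.

To bound its cost, take $R=R_j$. The narrow cuts are covered by Lemma~\ref{lem:harvest} with $J=J_j$. The cuts with $p(X)\ge\eta R$ are covered by Lemma~\ref{lem:sample} with $L'=J_{j-1}$, at directed cost $6\eta$. Every other deficient cut has $d_x(X)>R/2$ and is covered by $2\eta\vec x$. The coordinatewise maximum of these vectors lies in $P$. So the expected total cost is at most
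\begin{align*}
&c(E_0)+(m+1/t+4\eta)+2c(x|_L)-2(1-1/e)m+50\eta\\
&\qquad\le2-0.26\,m+0.01\,\eps+54\eta\le2-\eps/6.
\end{align*}
The theorem follows with $\eps^*=\eps/6=\eps_0/120$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{A17} D. Adjiashvili. Beating approximation factor two for weighted tree augmentation with bounded costs. SODA 2017.
\bibitem{B94} B. S. Baker. Approximation algorithms for NP-complete problems on planar graphs. J. ACM 41, 1994.
\bibitem{B95} A. A. Bencz\'ur. A representation of cuts within $6/5$ times the edge connectivity with applications. FOCS 1995.
\bibitem{BG08} A. A. Bencz\'ur and M. X. Goemans. Deformable polygon representation and near-mincuts. Math. Oper. Res. 33, 2008.
\bibitem{BGJ20} J. Byrka, F. Grandoni and A. Jabal Ameli. Breaching the 2-approximation barrier for connectivity augmentation: a reduction to Steiner tree. STOC 2020.
\bibitem{CCPV07} G. Calinescu, C. Chekuri, M. P\'al and J. Vondr\'ak. Maximizing a submodular set function subject to a matroid constraint. IPCO 2007.
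\bibitem{CTZ21} F. Cecchetto, V. Traub and R. Zenklusen. Bridging the gap between tree and connectivity augmentation: unified and stronger approaches. STOC 2021.
\bibitem{CF98} V. Chepoi and B. Fichet. A note on circular decomposable metrics. Geom. Dedicata 69, 1998.
\bibitem{CDKS26} V. Cohen-Addad, M. Drygala, N. Klein and O. Svensson. A strong linear programming relaxation for weighted tree augmentation. arXiv:2603.29582.
\bibitem{CLPPS14} M. Cygan, D. Lokshtanov, M. Pilipczuk, M. Pilipczuk and S. Saurabh. Minimum bisection is fixed parameter tractable. STOC 2014.
\bibitem{FKK26} C.-H. Fu, N. Klein and Z. K. Koh. From fractional 3-edge-connectivity to 2-edge-connectivity. arXiv:2612.04536.
\bibitem{FG65} D. R. Fulkerson and O. A. Gross. Incidence matrices and interval graphs. Pacific J. Math. 15, 1965.
\bibitem{GGTW09} H. N. Gabow, M. X. Goemans, \'E. Tardos and D. P. Williamson. Approximating the smallest $k$-edge connected spanning subgraph by LP-rounding. Networks 53, 2009.
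\bibitem{GJT22} F. Grandoni, A. Jabal Ameli and V. Traub. Breaching the 2-approximation barrier for the forest augmentation problem. STOC 2022.
\bibitem{GLS88} M. Gr\"otschel, L. Lov\'asz and A. Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
\bibitem{H95} D. Haussler. Sphere packing numbers for subsets of the Boolean $n$-cube with bounded Vapnik--Chervonenkis dimension. J. Combin. Theory A 69, 1995.
\bibitem{HKZ24} D. E. Hershkowitz, N. Klein and R. Zenklusen. Ghost value augmentation for $k$-edge-connectivity. STOC 2024.
\bibitem{HK26} F. Hommelsheim and J. Kollenberg. Breaking the factor-two barrier for bounded-cost weighted two-edge-connected spanning subgraph. arXiv:2612.07810.
\bibitem{J01} K. Jain. A factor 2 approximation algorithm for the generalized Steiner network problem. Combinatorica 21, 2001.
\bibitem{K00} D. R. Karger. Minimum cuts in near-linear time. J. ACM 47, 2000.
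\bibitem{KV94} S. Khuller and U. Vishkin. Biconnectivity approximations and graph carvings. J. ACM 41, 1994.
\bibitem{KS25} N. Kumar and C. Swamy. Almost tight additive guarantees for $k$-edge-connectivity. FOCS 2025.
\bibitem{NNI97} H. Nagamochi, K. Nishimura and T. Ibaraki. Computing all small cuts in an undirected network. SIAM J. Discrete Math. 10, 1997.
\bibitem{P10} D. Pritchard. $k$-edge-connectivity: approximation and LP relaxation. WAOA 2010.
\bibitem{S03} A. Schrijver. \emph{Combinatorial Optimization}. Springer, 2003.
\bibitem{T18} K. Takazawa. M-convexity of the minimum-cost packings of arborescences. arXiv:1805.08381.
\bibitem{TZ23} V. Traub and R. Zenklusen. A $(1.5+\eps)$-approximation algorithm for weighted connectivity augmentation. STOC 2023.
\bibitem{TZ25} V. Traub and R. Zenklusen. Better-than-2 approximations for weighted tree augmentation and applications to Steiner tree. J. ACM 72, 2025.
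\bibitem{V10} K. Varadarajan. Weighted geometric set cover via quasi-uniform sampling. STOC 2010.
\end{thebibliography}

\appendix

\section{Omitted Proofs from Section~\ref{sec:tools}}\label{app:tools}

\begin{proof}[Proof of Lemma~\ref{lem:root}]
Let $U$ be the set of non-root vertices. Let $\mathcal M$ be the union of $k$ graphic matroids on the arcs inside $U$. Allow a capacity $\nu_a\le1$ on each arc leaving the root.

We may minimize over the vectors that respect the capacities, lie in the independence polytope of $\mathcal M$, and have in-degree at least $k$ on $U$. Every such vector is in $P$, because a set $X$ spans at most $k(|X|-1)$. Conversely, every point of $P$ dominates a convex combination of unions of $k$ disjoint arborescences. Dualizing the degree constraints shows that the optimum is $\max_{p\in\mathbb{R}^U_{\ge0}}G(p)$, where
\[
G(p)=k\,p(U)-\int_0^\infty\mathrm{rank}_{\mathcal M}\{a:p_{\mathrm{head}(a)}-\gamma_a>t\}\,dt-\sum_{a\text{ leaving the root}}\nu_a(p_{\mathrm{head}(a)}-\gamma_a)_+.
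\]
The function $G$ is supermodular with respect to coordinatewise maximum and minimum. An \emph{upgrade} raises capacities or lowers costs on some arcs leaving the root. It subtracts from $G$ a nondecreasing separable function.

Let $D_1,D_2$ come from upgrades on disjoint sets of arcs, and let $p_i$ maximize $G-D_i$. Then
\[
(G-D_1)(p_1)+(G-D_2)(p_2)\le G(p_1\vee p_2)+(G-D_1-D_2)(p_1\wedge p_2).
\]
So an upgrade saves no more after a disjoint upgrade than before it.

(a) Start with the capacities $\nu=z$, where the optimum is at most $\gamma(z)$. The first upgrade discounts $I$ and raises its capacities to $1$. The second raises all other capacities to $1$. After the second upgrade, the first one takes the optimum from at least $g(\emptyset)$ down to $g(I)$. So it saves at least $g(\emptyset)-g(I)$ at the start as well.

(b) The function $v(I)=g(\emptyset)-g(I)$ is monotone and submodular. Write $z$ as the expectation of an integral $y\in P$. Then $\E[v(J\cap y)]\ge v^*:=g(\emptyset)-\gamma^J(z)$. By submodularity, $\sum_{a\in J}z_a(v(I+a)-v(I))\ge v^*-v(I)$ for every $I$.

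Let each $a\in J$ arrive at an independent exponential time of rate $z_a$. The expectation of $v$ on the arrived arcs has derivative at least $v^*$ minus itself. So it is at least $(1-e^{-\lambda})v^*$ at time $\lambda$, when $a$ has arrived with probability at most $\lambda z_a$. This is the argument of \cite{CCPV07}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tree}]
Any set $Y\ne V$ can be partitioned into at most $2d_w(Y)$ cohesive \emph{pieces}, each with boundary at most $d_w(Y)$. To do so, split repeatedly along partitions of weight at most $1/20$. This never increases a boundary, and $t$ pieces satisfy $t\le d_w(Y)+(t-1)/10$.

The children of $V$ are $\{r\}$ and the pieces of $V\setminus\{r\}$. Let $S$ be another node with $|S|\ge2$. If $S$ has a partition into two sets of boundary at most $3C$, their at most $12C$ pieces become its children.

Suppose there is no such partition. Then $d_w(S)>2C$, since otherwise we could split off one vertex. If $d_w(X)\le C$ and $X$ splits $S$, then $d_w(S\cap X)+d_w(S\setminus X)\le5C$. So one of these two sets has boundary at most $2C$. It therefore suffices to partition $S$ into cohesive parts of boundary at most $2C$, such that every $Y\subseteq S$ with $d_w(Y)\le2C$ meets at most $s$ parts.

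Start from the singletons, and suppose that $Y$ meets more than $s$ parts. It splits at most $40C$ of them. While some split part $T$ has $d_w(Y\setminus T)<d_w(Y)$, remove $T$ from $Y$. Afterwards each split part satisfies $d_w(T\setminus Y)\le d_w(T)$, by posimodularity.

Replace the parts meeting $Y$ by the pieces of $Y$ and of the sets $T\setminus Y$. This creates at most $4C(1+40C)$ parts and removes at least $s-40C$. So the number of parts decreases. All candidate sets can be enumerated in polynomial time \cite{NNI97}.
\end{proof}

\section{Omitted Proofs from Section~\ref{sec:bounded}}\label{app:bounded}

\begin{proof}[Proof of Lemma~\ref{lem:zones}]
Let $e\in\delta(X)$ be located at $S$, which $X$ splits. Let $R\in\cR(X)$ contain the end of $e$ in $X$.

(a) Suppose that $e\notin\delta(R)$. For type I we have $X\not\subseteq R$, so $S$ is tied to $R$. For type II, either $S$ is in the cell of $R$, or it lies below a child cell root $R'\subsetneq t(X)$. In the second case $X\not\subseteq R'$, so $S$ is tied to $R'$. Thus $e\in N(R)\cup\Lambda(R)$ in all cases. This proves (a), since the members of $\cR(X)$ are within distance $s$ of each other.

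(b) For type I, the roots have the same depth, and their levels differ by less than $s$. Since they are safe, either all are light or none is a top. So they have the same zone $B$. Let $e\notin\Lambda(R)$.

Suppose first that $e\in\delta(R)$. If $R$ is light, its level is at least $\ell+2$, so $e$ joins two light siblings. Otherwise $R$ is not a top, and $S$ is in the cell of $R^\uparrow$. The child of $S$ that contains $R$ is then $R$ or not a cell root, so it is not light. In both cases $e\in E_B$.

Now let $S\subseteq R$. We claim that $e$ does not join two light children of $S$. If $X\not\subseteq S$, this follows from ($*$), and this covers type I. If $S=t(X)$, it follows from the property of type II. If $S\supsetneq t(X)$, the child containing $t(X)$ is not a cell root.

It remains to check that a child cell root $R'\supseteq S$ is not a top. Its depth is not $\equiv o$, because $R$ is safe. It is not light either. Indeed, both sides of $X$ meet $R'$, while one side meets only children of level at most $2s$ at the parent of $R'$. Hence $e\in E_B$.
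\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:simple}]
Apply Lemma~\ref{lem:tree} to $(x+O)/(2k)$ with $C=q/k$. This gives a tree $\cT'$ with parameter $s'$, whose nodes have $d_x,d_O\le6q$. We show that, at each node $N$ of $\cT'$, boundedly many children contain an end of an edge of $F^*_\sigma$. The nodes containing such ends, together with $V$, then form the required family.

If $\sigma=\{T,T'\}$ with $T\ne T'$ and $F^*_\sigma\ne\emptyset$, then $T$ or $T'$ is in the certificate of a good cut. So $|F^*_\sigma|\le q$, and we are done. Let $\sigma=\{T\}$ and $N\ne V$.

Call a set \emph{small} if it meets at most $s'$ children of $N$, and \emph{big} otherwise. Every set in the certificate of a good cut is small or has a small complement. Join two classes of $N$ if the $x$-weight between them is at least $\eta/(s'+1)^2$. This graph has bounded degree. The classes met by a small set that is cohesive for $x/k$ are pairwise within distance $s'$.

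If $T$ is small, we are done. Otherwise consider the big nodes of $\cT$ that are contained in $T$ and occur in certificates of good cuts meeting $T$. Any two intersect, so there is a smallest one, $T^*$.

Call a class \emph{basic} if it is $V\setminus N$, or meets $V\setminus T^*$, or meets a small child of $T^*$ that is not light. There are boundedly many basic classes. Each class has $d_O\le6q$. So it suffices to show that every $e\in F^*_\sigma$ has an end in a class within distance $2s'+1$ of a basic class.

Let $e\in\delta(X)$ for a good cut $X$. If $X$ is big, its complement is small, cohesive and contains $r$, and we are done. If $X$ is small and $X\not\subseteq T^*$, we are done as well. So let $X\subseteq T^*$. Its certificate then contains the sequence $T=R_0\supseteq S_0\supsetneq R_1\supseteq\dots\supseteq S_j=t(X)$.

If $t(X)=T^*$, then $e$ has an end outside the light children of $T^*$. The other children are in the certificate, so they are small by minimality of $T^*$. Hence this end is in a basic class.

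Otherwise let $Y\supseteq X$ be the first set of the sequence that is properly contained in $T^*$. It is small and cohesive. There are three possibilities.
\begin{itemize}
\item $Y=R_{i+1}$. Then $Y$ is a child of $S_i=T^*$ and is not light, so its classes are basic.
\item $Y=S_i$ is tied to $R_i\supseteq T^*$ by weight. Then $Y$ sends $x$-weight at least $\eta$ to the small set $V\setminus T^*$. So $Y$ meets a class within distance $1$ of a basic one.
\item $Y=S_i$ is tied to $R_i\supseteq T^*$ through $W_i$. Both sides of $W_i$ are cohesive and meet $Y$ and $V\setminus T^*$, and one side is small. So $Y$ meets a class within distance $s'$ of a basic one.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dp}]
A \emph{state} is a triple $(S,J,f)$, where $d_x(S)\le Q$ and $J\subseteq\delta(S)$ has at most $Q$ edges. Its \emph{terminals} are the ends of $J$ in $S$, together with $r$ if $r\in S$. The function $f$ maps sets of terminals to $\{0,\dots,k\}$. There are polynomially many states.

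A \emph{realization} of the state is a vector $y$ on the arcs inside $S$, together with a set $F$ of edges inside $S$ whose arcs have $y=1$. We require that every nonempty $Y\subseteq S$ with terminal set $Z$ is entered by $y$-value at least $f(Z)$.

We process the states by increasing $|S|$ and store one realization for each. For $(S,J,f)$, try all collections of at most $Q$ realized states $(S_i,J_i,f_i)$ on disjoint proper subsets of $S$. The sets $J$ and $J_i$ must agree on every edge common to two of the boundaries. Let $S_0=S\setminus\bigcup_iS_i$ and $I=\bigcup_iJ_i\setminus J$.

Inside each $S_i$ use the stored realization. Between the parts, set $y=1$ on the arcs of $I$ and $y=0$ on all other arcs, and add $I$ to $F$. Inside $S_0$, choose $y$ of least cost by the following LP.

Choose $Y_0\subseteq S_0$. For each $i\ge1$, either skip $S_i$ or choose a set $Z_i$ of its terminals. At least one $S_i$ must not be skipped if $Y_0=\emptyset$. This choice determines which arcs of $I$ enter the chosen set, and determines its set $Z$ of terminals of $S$. The constraint is
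\[
\rho_{y|S_0}(Y_0)+\sum_{i\text{ not skipped}}f_i(Z_i)+\#\{\text{entering arcs of }I\}\ge f(Z).
\]
There are boundedly many patterns on the terminals, so the constraints can be separated by minimum cut computations. They guarantee a realization, and we store the one with least $\gamma(y)-b(F)$. The output is the realization of $(V,\emptyset,f)$ with $f(\emptyset)=k$ and $f(\{r\})=0$.

Let $F^*\subseteq O$ be $Q$-simple. Give each member $S$ of its laminar family the set $J=O\cap\delta(S)$. Let $f(Z)$ be the least number of arcs of $\vec O$ inside $S$ that enter a nonempty set with terminal set $Z$, truncated at $k$. For the states of the children of $S$, the vector $\vec O$ is feasible in the LP. Every edge of $F^*$ lies in one of the sets $I$. The claim follows by induction over the family.
\end{proof}

\section{Details on Independent Sampling}\label{app:sample}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
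We take $y\ge\eta x$, which handles the cuts with $d_x(X)\ge p(X)/\eta$. Group the other cuts by dyadic scales $M\le p(X)<2M$, where $\max\{M_0,a/\eta\}\le M\le k$. For each scale we \emph{restore} some links $e$, which means setting $y_e=(1+4\eta)x_e$. We will show that a link is restored at scale $M$ with probability $O(\sqrt{\log M/M})$. Here and below, constants depend only on $\eta$. For large $M_0$ these probabilities sum to at most $\eta$, so $\E[c(y)]\le3\eta$.

Fix $M$, and use the weights $w=E_0/k+x/M$. Every cut has weight at least $1$, and degrees are at most $3$. The cuts of this scale have weight at most $C=1+2/\eta$. Let $\cT$ and $s$ be given by Lemma~\ref{lem:tree}.

\emph{Few traces.} The sets of boundary weight at most $3C$ have $t^{O(1)}$ different traces on any $t\ge2$ vertices. Indeed, $2w$ dominates a convex combination of spanning trees. So each such set has at most $12C$ boundary edges in a random one of these trees, with probability at least $1/2$. For a fixed tree, such sets have $t^{O(1)}$ traces, because $t$ vertices divide the subtree they span into fewer than $2t$ paths. This is the counting argument of \cite{K00}.

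\emph{Pieces.} Let $\gamma=1/60$, and let $X$ be a cut of this scale. The nodes that $X$ splits form a subtree with at most $20C$ leaves, by cohesion. Partition this subtree into $O(1)$ single nodes and $O(1)$ \emph{thin} paths. On a thin path, every node has exactly one split child, and the edges of $\delta(X)$ located on the path weigh at most $\gamma$ in total.

The links of $\delta(X)$ located on one thin path form a \emph{piece}. At a single node, every link of $\delta(X)$ lies in $\delta(T)$ for one of at most $s$ children $T$. Group these links by the first such $T$ to get further pieces. In total there are at most $n_3=O(1)$ pieces. For a link $e$ of a piece, its \emph{upper part} consists of the links of that piece located at the node of $e$ or above it.

\emph{Upper parts are local.} We claim that, for each link $e$, all its upper parts over all cuts $X$ lie in one set $\mathcal U(e)$ with $x(\mathcal U(e))=O(M)$. Let $e$ be located at $S$. Upper parts from single nodes lie in the boundaries of the two children that contain the ends of $e$. An upper part from a thin path has three kinds of links.

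The links in $\delta(S)$ have $x$-value at most $3CM$.

Next consider the links located at $S$. Join two children of $S$ if the weight between them is at least $\gamma/s^2$. This graph has bounded degree. Take the at most $s$ children met by the side of $X$ given by Lemma~\ref{lem:tree}(b). They induce a connected graph. Otherwise a component without the split child would be separated from the rest of $S$ by weight at most $2\gamma$, contrary to cohesion. So these links lie in the boundaries of the children within distance $s$ of a child containing an end of $e$.

The remaining links have both ends in $S^+\setminus S$, where $S^+$ is the top of the path. Call a pair $(X,S^+)$ \emph{admissible} if $d_w(X)\le C$, $S^+\supseteq S$ is a node, and the edges of $\delta(X)$ inside $S^+$ but not inside $S$ weigh at most $\gamma$. The \emph{distance} of two such pairs is the weight of the edges of $\delta(S)$ whose end in $S$ lies in exactly one of the two cuts.

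Suppose that $(X,S^+)$ and $(X',S'^+)$ have distance at most $\gamma$ and $S^+\subseteq S'^+$. The set $(X\triangle X')\cap(S^+\setminus S)$ is joined to the rest of $S^+$ by weight at most $3\gamma$. By cohesion it is empty. So the remaining links of the first pair are among those of the second.

Scan the admissible pairs by decreasing $S^+$, and keep a pair if its distance to all pairs kept so far exceeds $\gamma$. The trace bound gives bounded VC-dimension, so only $O(1)$ pairs are kept \cite{H95}. Each contributes $x$-value at most $\gamma M$. This proves the claim.

\emph{Restoring.} Restore $e$ if one of its upper parts $J$ satisfies
\[
|F\cap J|<(1+4\eta)\,x(J\cap L')-\eta M/n_3.
\]
Membership of a link in an upper part is determined by the membership of its ends in $O(1)$ sets of boundary weight at most $3C$. So the upper parts have $t^{O(1)}$ traces on any $t\ge2$ links. We also have $\E|F\cap\mathcal U(e)|=O(M)$. By symmetrization and the maximal inequality for Rademacher sums, the expected largest deviation of $|F\cap J|$ from its mean is $O(\sqrt{M\log M})$. Markov's inequality gives the claimed probability.

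Finally, consider a piece of $X$ and its lowest link that is not restored, if there is one. All links below it are restored, and its upper part falls short by at most $\eta M/n_3$. Summing over the pieces, the value of $\max\{F,y\}$ on $\delta(X)$ is at least
\[
(1+4\eta)(p(X)-a)-\eta M\ge\big((1+4\eta)(1-\eta)-\eta\big)\,p(X)\ge p(X).\qedhere
\]
\end{proof}

\end{document}
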